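\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\cl}{\overline}
\newcommand{\on}[1]{\operatorname{#1}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\e}{\mathbf e}

\title[Indecomposable algebras in transcendence degree four]{Indecomposable division algebras with involution in transcendence degree four}
\author{Claude}
\date{Autonomous unpublished manuscript}

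\begin{document}

\begin{abstract}
A classical question going back to Albert asks whether every division algebra with an involution of the first kind is a tensor product of quaternion algebras. Let $F$ be a function field of transcendence degree $d$ over an algebraically closed field of characteristic zero. The answer over $F$ is positive if $d\leq 3$, while the known counterexamples have $d\geq 5$. We show that the answer is negative for every $F$ with $d\geq 4$, for example for $\C(z_1,z_2,z_3,z_4)$. The main step is a Hodge-theoretic obstruction to the descent of a biquaternion algebra along a double cover of threefolds.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field of characteristic different from $2$ and $D$ be a central division $F$-algebra. We say that $D$ is \emph{indecomposable} if it is not the tensor product of two central $F$-algebras of degree greater than $1$. Albert \cite{albert} proved that $D$ has an $F$-linear involution if and only if its exponent divides $2$, and that such an algebra of degree $4$ is a tensor product of two quaternion algebras. By Merkurjev's theorem \cite{merkurjev}, every algebra of exponent $2$ is Brauer equivalent to a tensor product of quaternion algebras. Albert's question, whether it is isomorphic to such a product, was answered in \cite{art}.

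\begin{thm}[Amitsur--Rowen--Tignol]\label{art-thm}
There exist indecomposable division algebras of degree $8$ and exponent $2$.
\end{thm}

One would like to know over which fields such algebras exist; see \cite{abgv} for a survey of problems of this kind. The construction of \cite{art} starts from a Brauer class split by a triquadratic extension and then adjoins three variables. Over an algebraically closed ground field, Tsen's theorem therefore forces the transcendence degree to be at least $5$. Examples of this type in transcendence degree $5$ come from \cite[\S 5]{eltw} and \cite[\S 5]{stw}. Karpenko \cite{karpenko} proved that the generic algebra of degree $8$ and exponent $2$ is indecomposable. Barry \cite{barry} found an example whose center has $2$-cohomological dimension $3$, but this center is obtained from an infinite tower of function fields. Indecomposable algebras of odd prime exponent were constructed by Tignol \cite{tignol87}, and examples of higher exponent over function fields of $p$-adic curves by Brussel--McKinnie--Tengan \cite{bmt}.

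In the other direction, the Tsen--Lang theorem easily implies that Albert's question has a positive answer in transcendence degree at most $3$ over an algebraically closed field. To our knowledge, the case of transcendence degree $4$ had remained open. We settle it, and in fact we answer the question for every function field over an algebraically closed field of characteristic zero.

\begin{thm}\label{main-thm}
Let $k$ be an algebraically closed field of characteristic zero, and let $F/k$ be a finitely generated extension of transcendence degree $d$.
\begin{enumerate}
\item If $d\leq 3$, every central division $F$-algebra of exponent $2$ is a tensor product of quaternion algebras.
\item If $d\geq 4$, there is an indecomposable central division $F$-algebra of degree $8$ and exponent $2$.
\end{enumerate}
\end{thm}

Part (1) is well known. All the examples in (2) come from a single algebra.

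\begin{thm}\label{universal-thm}
There is a central simple algebra $A$ of degree $8$ and exponent $2$ over $\Q(z_1,\dots,z_4)$ with the following property. For every field $k$ of characteristic zero and every extension $F/k(z_1,\dots,z_4)$ of odd degree, the Brauer class of $A_F$ is not a sum of three quaternion classes. In particular, $A_F$ is an indecomposable division algebra.
\end{thm}

Tignol \cite{tignol78} showed that the class of any algebra of degree $8$ and exponent $2$ is a sum of four quaternion classes. By Theorem \ref{universal-thm}, his bound is attained over $\C(z_1,\dots,z_4)$. The proof also has the following consequence in dimension three.

\begin{cor}\label{descent-cor}
There are a quadratic extension $L/K$ of function fields of complex threefolds and a biquaternion $L$-algebra $B$ with split corestriction to $K$, such that $B\not\cong B_0\otimes_KL$ for every central simple $K$-algebra $B_0$.
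\end{cor}

Our argument uses topology and is specific to the prime $2$. It does not cover positive characteristic, and it does not decide whether indecomposable algebras of odd prime exponent $p$ and degree $p^2$ exist in transcendence degree $3$.

\medskip

The algebra $A$ approximates a class of the form $\beta+(a,t)$ over $K(\!(t)\!)$, where $K$ is the function field of a threefold $X$ and $K(\sqrt a)$ is that of a double cover $Y\to X$. The approximation is possible by a theorem of Saltman--Tignol \cite{saltman-tignol}. The link between decompositions of $\beta+(a,t)$ and the descent of $\beta_{K(\sqrt a)}$ is due to Barry \cite{barry}. The threefold $X$, a quotient of the product of a Dwork quartic and an elliptic curve, is modeled on Perry's counterexample to the period-index conjecture \cite{perry}. The idea of bounding the index of a Brauer class through the integrality of Chern classes is due to Kresch \cite{kresch} and Hotchkiss \cite{hotchkiss}. The new ingredients are a refinement of this idea which obstructs descent (Proposition \ref{parity}), and a double cover which lowers the index of $\beta$ while preserving the obstruction (Theorem \ref{threefold-thm}).

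\subsection*{Notation}
We refer to \cite{lam} for quadratic forms. We write $I^2F$ for the square of the fundamental ideal of the Witt ring of $F$, and $c\colon I^2F\to\Br(F)[2]$ for the Clifford invariant. An \emph{Albert form} of a class $\beta\in\Br(F)$ is a $6$-dimensional form $q$ in $I^2F$ such that $c(q)=\beta$. By Jacobson's theorem \cite[(16.3)]{kmrt}, any two Albert forms of $\beta$ are similar.

We view $\cl{\Q}$ as a subfield of $\C$. The cohomology of a complex variety is the singular cohomology of its complex points, and we identify $\mu_n$ with $\Z/n$ by means of $e^{2\pi i/n}$. For a smooth complex variety $V$, the Kummer sequence gives a homomorphism
\[\e\colon H^2(V,\Q)\to H^2(V,\Q/\Z)\to\Br(V),\]
which vanishes on integral classes and on rational multiples of divisor classes. If $V$ is projective, we identify classes of top degree with numbers. We call a class in $H^2(V,\Q)$ \emph{numerically trivial} if it has degree zero on every algebraic curve. Such a class is not assumed to be algebraic.

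\section{The theorem of Saltman--Tignol}

Saltman and Tignol \cite{saltman-tignol} proved that the center of the generic algebra of degree $8$ with involution is retract rational. They did so by establishing the following equivalent lifting property.

\begin{thm}[Saltman--Tignol]\label{st-thm}
Let $R$ be a local algebra over an infinite field of characteristic different from $2$, and let $\kappa$ be its residue field. Every central simple $\kappa$-algebra of degree $8$ with an orthogonal involution is the reduction of an Azumaya $R$-algebra with an $R$-linear involution.
\end{thm}

\begin{cor}\label{approx}
Let $F$ be a discretely valued field of characteristic zero, with completion $\widehat F$. Let $\widehat A$ be a central simple $\widehat F$-algebra of degree $8$ and exponent $2$. Then $\widehat A\cong A\otimes_F\widehat F$ for some central simple $F$-algebra $A$ of degree $8$ and exponent $2$.
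\end{cor}

\begin{proof}
The algebra $\widehat A$ has an orthogonal involution, and both are defined over a subfield $\Q(w_1,\dots,w_N)$ of $\widehat F$. This subfield is the residue field of a point of $\A^N_{\Q}$. Applying Theorem \ref{st-thm} to the local ring of this point and spreading out, we obtain an open subscheme $W\subset\A^N_{\Q}$, an Azumaya algebra $\mc A$ with involution over $W$, and a point $w\in W(\widehat F)$ such that $\mc A_w\cong\widehat A$.

The scheme of isomorphisms between $\mc A$ and the constant algebra $\widehat A$ is smooth over $W_{\widehat F}$, and it has a rational point above $w$. By the implicit function theorem, $\mc A_{w'}\cong\widehat A$ for all $w'\in W(\widehat F)$ close to $w$. Since $F$ is dense in $\widehat F$, we may choose $w'\in W(F)$ and set $A\coloneqq\mc A_{w'}$.
\end{proof}

\section{The threefolds \texorpdfstring{$X$ and $Y$}{X and Y}}\label{construction}

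All varieties in this section are complex varieties, and we will arrange for them to be defined over $\cl{\Q}$. For this we use a theorem of Andr\'e \cite{andre}, in the form of \cite[Theorem 1.1, Proposition 3.6]{maulik-poonen}: in a smooth projective family over an irreducible $\cl{\Q}$-variety, there is a closed fiber for which the specialization map from the N\'eron--Severi group of the geometric generic fiber is an isomorphism.

\subsection{The Dwork quartic}
For $u\in\C$ with $u^4\neq 256$, let $S\subset\P^3$ be the smooth surface
\[x_0^4+x_1^4+x_2^4+x_3^4+ux_0x_1x_2x_3=0.\]
It is preserved by the group
\[\Gamma\coloneqq\{\on{diag}(1,\zeta_1,\zeta_2,\zeta_3):\zeta_j^4=1,\ \zeta_1\zeta_2\zeta_3=1\}\cong(\Z/4)^2,\]
and $\mc O_S(1)$ is $\Gamma$-linearized.

\begin{lemma}\label{pic-invariant}
We may choose $u\in\cl{\Q}$ so that $\on{Pic}(S)^\Gamma$ is generated by $\mc O_S(1)$.
\end{lemma}

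\begin{proof}
By Griffiths' theory \cite[Chapter 6]{voisin}, the primitive part of $H^{2-q,q}(S)$ is the part of degree $4q$ of the Jacobian ring. This identification is $\Gamma$-equivariant because $\Gamma\subset\on{SL}_4$. Up to a non-zero scalar, the derivative of the period map with respect to $u$ is multiplication by $m=x_0x_1x_2x_3$. For $u=0$ the Jacobian ring is $\C[x_0,\dots,x_3]/(x_0^3,\dots,x_3^3)$, and its invariants of degree $4$ and $8$ are spanned by $m$ and $m^2\neq0$. Thus no non-zero invariant primitive class stays of type $(1,1)$ along the whole pencil, and $\on{Pic}(S)^\Gamma$ has rank $1$ for very general $u$. By Andr\'e's theorem, the same holds for some $u\in\cl{\Q}$. Finally, $\mc O_S(1)$ is not divisible, because it has square $4$ in an even lattice.
\end{proof}

We fix such a $u$. Let $C_j\subset S$ be the curve $x_j=0$. It is a Fermat quartic on which $\Gamma$ acts faithfully. The points of $S$ with non-trivial stabilizer form the six orbits $C_j\cap C_k$, where $j<k$. The stabilizer $\Gamma_s$ of a point $s\in C_j\cap C_k$ is cyclic of order $4$, and a generator acts on local equations of $C_j$ and $C_k$ by $i$ and $-i$.

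Let $Z\coloneqq S/\Gamma$, let $Z^\circ$ be its smooth locus, and let $H_j\subset Z$ be the image of $C_j$. Then $Z$ has six singular points $z_{jk}\in H_j\cap H_k$, all of type $A_3$. We have $\omega_Z\cong\mc O_Z$, and the minimal resolution $\widetilde Z$ of $Z$ is a K3 surface. The fiber of $\widetilde Z$ above $z_{jk}$ is a chain of three $(-2)$-curves. The strict transforms of $H_j$ and $H_k$ meet this chain transversally, at its two opposite ends.

\begin{lemma}\label{z-lemma}
The class group $\on{Cl}(Z)$ is generated by $H_0,\dots,H_3$, and the group $H^3(Z^\circ,\Z)$ is torsion-free.
\end{lemma}

\begin{proof}
Weil divisors on $Z$ correspond to $\Gamma$-invariant divisors on $S$. By Lemma \ref{pic-invariant}, such a divisor is of the form $nC_0+\on{div}(g)$, where $\Gamma$ acts on the function $g$ by a character. The product of $g$ with a suitable monomial in the $x_j/x_0$ is invariant, which proves the first assertion.

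Let $N\subset\widetilde Z$ be the exceptional locus. By duality, $H^3(Z^\circ,\Z)\cong H_1(\widetilde Z,N;\Z)$. This group embeds in $H_0(N,\Z)$, because $H_1(\widetilde Z,\Z)=0$.
\end{proof}

\subsection{A conic bundle}
We consider the quaternion class
\[\theta\coloneqq\bigl((x_1/x_0)^4,(x_2/x_0)^4\bigr)\in\Br(\C(Z)).\]

\begin{lemma}\label{conic}
The class $\theta$ is not zero. There is a Severi--Brauer scheme $p\colon P\to Z$ of relative dimension $1$, defined over $\cl{\Q}$, whose generic fiber has class $\theta$.
\end{lemma}

It will be important that $p$ is smooth also above the singular points of $Z$.

\begin{proof}
Let $I,J\in\on{GL}_2(\Q)$ satisfy $I^2=J^2=1$ and $IJ=-JI$. Let $\Gamma\to\ang{I,J}/\{\pm1\}$ be the homomorphism for which $\on{diag}(1,\zeta_1,\zeta_2,\zeta_3)$ conjugates $I$ to $\zeta_1^2I$ and $J$ to $\zeta_2^2J$. Pulling back the group $\ang{I,J}$, we get a central extension $\widetilde\Gamma$ of $\Gamma$ by $\{\pm1\}$ in which $-1$ is a commutator. We call a $\widetilde\Gamma$-equivariant vector bundle \emph{odd} if $-1$ acts on it by $-1$.

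The bundle $\mc E=\mc O_S^2$ is odd. The $\Gamma$-invariants of the generic fiber of $\mc End(\mc E)$ are generated by $(x_1/x_0)^2I$ and $(x_2/x_0)^2J$, and so they form a quaternion algebra of class $\theta$. If $\theta$ were zero, $\P(\mc E)$ would have an equivariant rational section, and hence $\mc E$ would contain an odd line bundle. By Lemma \ref{pic-invariant}, this line bundle would also have a $\Gamma$-linearization. The two linearizations would differ by a character of $\widetilde\Gamma$ which is non-trivial on the commutator $-1$, which is impossible.

For $s\in C_j\cap C_k$, the inverse image of $\Gamma_s$ in $\widetilde\Gamma$ is abelian. It acts on the fiber $\mc E_s$ by two characters, whose ratio $\rho_s$ is a character of $\Gamma_s$, defined up to inversion. For $\mc E=\mc O_S^2$, each $\rho_s$ has order $2$. We will modify $\mc E$, without changing its generic fiber, so that every $\rho_s$ becomes trivial.

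Let $\mc E$ be any odd bundle of rank $2$, and let $C$ be one of the $C_j$. Choose one point $s$ in each non-free orbit of $C$, and an eigenline $\lambda_s\subset\mc E_s$. We claim that some equivariant line subbundle $\mc N\subset\mc E|_C$ has fiber $\lambda_s$ at each $s$. By Tsen's theorem for the function field of $C/\Gamma$, there is an odd line bundle $\mc N_0$ on $C$. Since $\Gamma_s$ acts faithfully on the tangent line of $C$ at $s$, after twisting $\mc N_0$ by multiples of the non-free orbits we may assume that $(\mc N_0)_s\cong\lambda_s$ as representations. These isomorphisms extend to a section of $\mc Hom(\mc N_0,\mc E|_C)$ over an invariant affine neighborhood of the non-free orbits, and by averaging we can take this section to be invariant. The saturation of its image is the required $\mc N$.

The kernel $\mc E'$ of $\mc E\to(\mc E|_C)/\mc N$ is an odd bundle of rank $2$, and we have an exact sequence
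\[0\to\bigl((\mc E|_C)/\mc N\bigr)\otimes\mc O_C(-C)\to\mc E'|_C\to\mc N\to0.\]
Thus, at each $s$, passing from $\mc E$ to $\mc E'$ multiplies one of the two characters, which we are free to choose, by a character of $\Gamma_s$ of order $4$. We do this successively for $C_0,\dots,C_3$. Each non-free orbit is affected exactly twice. After the first modification $\rho_s$ has order $4$, and one of the two choices for the second modification makes $\rho_s$ trivial.

All stabilizers now act trivially on the fibers of $\mc End(\mc E)$. This algebra therefore descends to an Azumaya algebra of degree $2$ on $Z$, and we let $P$ be its Severi--Brauer scheme. Every step can be carried out over $\cl{\Q}$.
\end{proof}

\subsection{The double cover}
Let $\mc H$ be a very ample line bundle on $Z$, and set $\mc L\coloneqq\omega_{P/Z}^{-1}\otimes p^*\mc H^{n}$. We take $n$ so large that $\mc L$ is very ample and the rank $3$ bundle $p_*\mc L$ is globally generated. A general $Z'\in|\mc L|$ then contains no fiber of $p$, and so it is finite and flat of degree $2$ over $Z$. It is \'etale above the points $z_{jk}$, and it is smooth above $Z^\circ$ by Bertini's theorem. Its minimal resolution is $\widetilde Z'\coloneqq Z'\times_Z\widetilde Z$. We write $H_j'\subset Z'$ for the inverse image of $H_j$.

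\begin{lemma}\label{nl}
We may choose such a $Z'$ over $\cl{\Q}$ so that $\on{NS}(\widetilde Z')$ is generated by the exceptional curves, the strict transforms of the $H'_j$, and the pullback of $\omega_{P/Z}$.
\end{lemma}

\begin{proof}
The generic fiber of $p$ is a conic without rational points, and all fibers of $p$ are integral. By Lemma \ref{z-lemma}, it follows that $\on{Cl}(P)$ is generated by $\omega_{P/Z}$ and the $p^{-1}(H_j)$.

We now use the Noether--Lefschetz theorem of Ravindra--Srinivas \cite[Theorem 1]{ravindra-srinivas}: if $\mc L$ is very ample on a normal complex projective threefold $P$ and $\omega_P\otimes\mc L$ is globally generated, then $\on{Cl}(P)\to\on{Cl}(Z')$ is an isomorphism for very general $Z'\in|\mc L|$. In our case $\omega_P\otimes\mc L\cong p^*\mc H^n$, so the conclusion of the lemma holds for very general $Z'$. The surfaces $\widetilde Z'$ form a smooth projective family over an open subscheme of $|\mc L|$, defined over $\cl{\Q}$, and specialization preserves the listed classes. We conclude by Andr\'e's theorem.
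\end{proof}

We fix such a $Z'$ and set $S'\coloneqq S\times_ZZ'$. This is a smooth surface with a $\Gamma$-action, and $S'/\Gamma=Z'$. It is an ample divisor in the $\P^1$-bundle $S\times_ZP$ over $S$. Hence it is connected and $H^1(S',\Z)=0$.

Let $E$ be an elliptic curve over $\cl{\Q}$. We let $\Gamma$ act on $E$ by translations, through an isomorphism $\Gamma\cong E[4]$, and we define
\[X\coloneqq(S\times E)/\Gamma,\qquad Y\coloneqq(S'\times E)/\Gamma.\]
The diagonal actions are free, so $X$ and $Y$ are smooth projective threefolds. The natural morphism $\pi\colon Y\to X$ is the base change of $Z'\to Z$ along $X\to Z$. In particular, it is finite of degree $2$.

\section{Albert forms and descent}

\begin{defin}
Let $L/K$ be a quadratic field extension and $\beta\in\Br(K)[2]$. We say that $(L/K,\beta)$ \emph{has Albert descent} if there is a quadratic form $\psi$ over $K$ such that $\psi_L$ is an Albert form of $\beta_L$.
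\end{defin}

We do not require $\psi$ itself to have trivial discriminant.

\subsection{Sums of three quaternion classes}
The next lemma is a version of Barry's reduction \cite{barry}.

\begin{lemma}\label{laurent}
Let $K$ be a field of characteristic zero containing $\sqrt{-1}$, let $a\in K^\times$ be a non-square, and let $\beta\in\Br(K)[2]$. Let $t\in K(\!(\varpi)\!)$ have odd valuation. If $\beta+(a,t)$ is a sum of three quaternion classes over $K(\!(\varpi)\!)$, then $(K(\sqrt a)/K,\beta)$ has Albert descent.
\end{lemma}

\begin{proof}
Set $L\coloneqq K(\sqrt a)$. We add up scalar multiples of the three norm forms, choosing the scalars so that a hyperbolic plane splits off at each of the two additions. This gives an $8$-dimensional form $q$ in $I^2K(\!(\varpi)\!)$ with $c(q)=\beta+(a,t)$.

Write $q=q_0\perp\varpi q_1$, where $q_0$ and $q_1$ are forms over $K$. Since $q$ has trivial discriminant, $q_0$ and $q_1$ have even dimension and the same discriminant $\delta$. We have
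\[c(q)=c(q_0\perp q_1)+(\delta,\varpi).\]
Taking residues, we find that $\delta=a$ modulo squares. In particular, $q_0$ and $q_1$ are non-zero and lie in $I^2L$ after extension to $L$. Since $\Br(L)$ injects into $\Br(L(\!(\varpi)\!))$, we get
\[\beta_L=c((q_0)_L)+c((q_1)_L).\]
If one of the $q_j$ has dimension $2$, it becomes hyperbolic over $L$, and we let $\psi$ be the other one. Otherwise each $q_j$ is similar to $\ang{1,u_j,v_j,au_jv_j}$ for some $u_j,v_j\in K^\times$. Then $\beta_L=(u_0,v_0)_L+(u_1,v_1)_L$, and we take $\psi=\ang{u_0,v_0,u_0v_0,u_1,v_1,u_1v_1}$.
\end{proof}

\subsection{A parity obstruction}
In this subsection, $Y\to X$ is any finite morphism of degree $2$ between smooth connected complex projective threefolds, and $\sigma$ is the associated involution of $Y$. We set $K\coloneqq\C(X)$ and $L\coloneqq\C(Y)$. Let $b\in H^2(X,\Z)$ and $\beta\coloneqq\e(b/2)\in\Br(X)[2]$. We denote their pullbacks to $Y$ by the same letters. Let $\tau\in H^2(Y,\Z)$ be a numerically trivial class.

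\begin{lemma}\label{split-divisor}
If $D\subset Y$ is a prime divisor such that $\beta_{\C(D)}=0$, then $b\cdot D\cdot\tau$ is even.
\end{lemma}

\begin{proof}
Let $\widetilde D$ be a resolution of $D$. Since $\Br(\widetilde D)$ injects into $\Br(\C(D))$, the Kummer sequence shows that the pullback of $b$ to $\widetilde D$ is congruent modulo $2$ to the class of a divisor. The class $\tau$ has degree zero on this divisor.
\end{proof}

\begin{prop}\label{parity}
Suppose that the index of $\beta_L$ divides $4$. Suppose also that there is an extension $K'/K$ of odd degree such that $(L'/K',\beta_{K'})$ has Albert descent, where $L'\coloneqq L\otimes_KK'$. Then there is a $\sigma$-invariant divisor $\Delta$ on $Y$ such that
\[b^2\cdot\tau\equiv b\cdot\Delta\cdot\tau\pmod 2.\]
\end{prop}

\begin{proof}
Let $\mc Y\to Y$ be the $\mu_2$-gerbe whose class is the reduction of $b$. Since the index of $\beta_L$ divides $4$, there is a coherent $\mc Y$-twisted sheaf $\mc F$ of rank $4$; see \cite[\S 3.1]{lieblich}. Replacing $\mc F$ by its double dual, we may assume that it is locally free over the complement $U\subset Y$ of a finite set. The group $\mu_2$ acts trivially on $\mc End(\mc F)$, $\bigwedge^2\mc F$ and $\det\mc F$, and so we may view them as vector bundles on $U$. The last one extends to a line bundle $\mc D$ on $Y$, and we set $\ell\coloneqq c_1(\mc D)$. Note that $U$ and $Y$ have the same cohomology in degrees at most $4$, and the same Chow groups in codimension at most $2$.

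We first show that
\begin{equation}\label{chern}
b^2\cdot\tau\equiv b\cdot\ell\cdot\tau\pmod 2.
\end{equation}
Topologically, $\mc Y$ is the gerbe of square roots of a line bundle with first Chern class $b$. The tensor product of $\mc F$ with the universal square root is a topological vector bundle $V$ of rank $4$ on $U$, such that $c_1(V)=\ell+2b$ and $\mc End(V)\cong\mc End(\mc F)$. Thus the class
\[c_2(\mc End(\mc F))=8c_2(V)-3(\ell+2b)^2\]
is algebraic. Since $\tau$ has degree zero on this class and on $\ell^2$, we obtain
\[12(b^2+b\cdot\ell)\cdot\tau=8c_2(V)\cdot\tau,\]
which implies (\ref{chern}).

The Pfaffian is a non-degenerate quadratic form $q\colon\bigwedge^2\mc F\to\mc D$ on $U$, whose even Clifford algebra is $\mc End(\mc F)\times\mc End(\mc F^\vee)$. This is the exceptional isomorphism $A_3=D_3$ of \cite[\S 15.D]{kmrt}. Hence, at any field-valued point of $U$ and for any basis of the fiber of $\mc D$, the form $q$ gives an Albert form of the value of $\beta$.

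Let $\psi$ be a form over $K'$ such that $\psi_{L'}$ is an Albert form of $\beta_{L'}$. By Jacobson's theorem, there is a basis $\lambda$ of the $L'$-line $\mc D_{L'}$ for which $q_{L'}/\lambda\cong\psi_{L'}$. Let $m\coloneqq[K':K]$. The norm $\nu\coloneqq N_{L'/L}(\lambda)$ is a rational section of $\mc D^{\otimes m}$. For every prime divisor $D\subset Y$, we have
\begin{equation}\label{norm}
\on{ord}_D(\nu)=\sum_{w}f_w\,w(\lambda).
\end{equation}
Here $w$ runs over the normalized valuations of $L'$ above $D$, the integer $f_w$ is the residue degree, and $w(\lambda)$ is computed with respect to a local generator of $\mc D$.

Suppose that $\beta_{\C(D)}\neq0$ and that $f_w$ is odd. Then $\beta$ is non-zero over the residue field of $w$, and so the reduction of $q$ at $w$ is not hyperbolic. Therefore $w(\lambda)$ is odd if and only if the second residue of $\psi_{L'}$ at $w$ is non-zero. The involution $\sigma$ extends to the non-trivial automorphism of $L'/K'$, and it preserves both $\beta$ and $\psi_{L'}$. It follows that $\beta_{\C(\sigma D)}\neq0$ and that $w(\lambda)\equiv(\sigma w)(\lambda)\pmod2$. From (\ref{norm}) we deduce that
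\[\on{ord}_D(\nu)\equiv\on{ord}_{\sigma D}(\nu)\pmod 2\qquad\text{whenever }\beta_{\C(D)}\neq0.\]

Let $\Delta$ be the sum of the prime divisors $D$ such that $\beta_{\C(D)}\neq0$ and $\on{ord}_D(\nu)$ is odd. We have just shown that $\Delta$ is $\sigma$-invariant. By Lemma \ref{split-divisor},
\[m\,b\cdot\ell\cdot\tau=b\cdot\on{div}(\nu)\cdot\tau\equiv b\cdot\Delta\cdot\tau\pmod2.\]
Since $m$ is odd, the conclusion follows from (\ref{chern}).
\end{proof}

\section{The classes \texorpdfstring{$b$ and $\tau$}{b and tau}}

We return to the threefolds $X$ and $Y$ of Section \ref{construction}, and we set $K\coloneqq\C(X)$ and $L\coloneqq\C(Y)$. If $\xi$ is a class of degree $2$ on $X$ or on $Y$, we write $\deg_E\xi$ for the degree of the pullback of $\xi$ to a curve $\{s\}\times E$ in $S\times E$ or $S'\times E$.

Let $X^\circ\subset X$ and $Y^\circ\subset Y$ be the inverse images of $Z^\circ$. Their complements are curves, and hence
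\begin{equation}\label{purity}
H^2(X,\Z)=H^2(X^\circ,\Z),\qquad H^2(Y,\Z)=H^2(Y^\circ,\Z).
\end{equation}

\begin{prop}\label{b-prop}
There is a class $b\in H^2(X,\Z)$ such that $\deg_Eb=4$ and such that, setting $\beta\coloneqq\e(b/2)$, the index of $\beta_L$ divides $4$.
\end{prop}

\begin{proof}
Let $\chi_1,\chi_2\colon\Gamma\to\mu_4=\Z/4$ be the characters given by $\zeta_1$ and $\zeta_2$. The $\Gamma$-cover $E\to E/\Gamma$ sends them to a basis of $H^1(E/\Gamma,\Z/4)$. For a suitable sign, it therefore sends $\eta\coloneqq\pm\chi_1\cup\chi_2\in H^2(\Gamma,\Z/4)$ to the class of a point. We also pull $\eta$ back to $Z^\circ$ by means of the $\Gamma$-cover $S\to Z$. By Lemma \ref{z-lemma}, the resulting class lifts to some $\gamma\in H^2(Z^\circ,\Z)$.

The two $\Gamma$-covers have the same pullback to $X^\circ$. Thus, if $f$ is the class of a fiber of $X\to E/\Gamma$, we have $f\equiv\gamma$ modulo $4$ on $X^\circ$. By (\ref{purity}), there is $b\in H^2(X,\Z)$ such that
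\[4b=f-\gamma\qquad\text{on }X^\circ.\]
As $\deg_Ef=16$ and $\gamma$ comes from $Z^\circ$, we have $\deg_Eb=4$.

Since $f$ is a divisor class, $\beta|_{X^\circ}$ is the pullback of $\beta_0\coloneqq\e(-\gamma/8)\in\Br(Z^\circ)$. The class $4\beta_0=\e(\gamma/2)$ is the image in the Brauer group of the reduction of $\eta$ modulo $2$, and so it is equal to $\theta$ at the generic point. The field $\C(Z')$ splits $\theta$, because $Z'\subset P$. Hence the exponent of $\beta_0$ over $\C(Z')$ divides $4$. By de Jong's theorem \cite{dejong}, exponent and index are equal over the function field of a complex surface. Since $\C(Z')\subset L$, the index of $\beta_L$ divides $4$.
\end{proof}

\begin{prop}\label{tau-prop}
There is a numerically trivial class $\tau\in H^2(Y,\Z)$ whose pullback to $S'\times E$ comes from a numerically trivial class $\tau'\in H^2(S',\Z)$ with $\tau'^{\,2}\equiv4\pmod 8$.
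\end{prop}

\begin{proof}
For each pair $(j,k)\in\{(1,2),(2,3),(3,1)\}$, choose one of the two points of $Z'$ above the singular point $H_j\cap H_k$. Since $Z'\to Z$ is \'etale there, the fiber of $\widetilde Z'$ above this point is a chain of $(-2)$-curves $e_1,e_2,e_3$. We number them so that $e_1$ meets the strict transform of $H'_j$ and $e_3$ meets that of $H'_k$. Set
\[w_{jk}\coloneqq-\tfrac14(3e_1+2e_2+e_3),\qquad w\coloneqq w_{12}+w_{23}+w_{31}.\]
We have $w_{jk}\cdot e_1=1$ and $w_{jk}\cdot e_2=w_{jk}\cdot e_3=0$, so that $w^2=-9/4$. The intersection number of $w$ with the strict transform of $H'_j$ is $0$ if $j=0$, and it is $-\frac34-\frac14=-1$ if $j=1,2,3$. Moreover, $w$ is orthogonal to the pullback of $\omega_{P/Z}$. By Lemma \ref{nl}, intersection with $w$ is an integer-valued function on $\on{NS}(\widetilde Z')$.

The quotient $H^2(\widetilde Z',\Z)/\on{NS}(\widetilde Z')$ is torsion-free by the Lefschetz $(1,1)$ theorem. Hence this function extends to $H^2(\widetilde Z',\Z)$, and by Poincar\'e duality the extension is intersection with some $v\in H^2(\widetilde Z',\Z)$. The class $v-w$ is numerically trivial. In particular, it is orthogonal to the exceptional curves, and so it is the pullback of a numerically trivial class $\cl v\in H^2(Z',\Q)$. Since $v\cdot w=w^2$, we have
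\[\cl v^{\,2}=v^2-w^2=v^2+\tfrac94.\]

Over the smooth locus of $Z'$, the class $\cl v$ is the image of the integral class $v$. We pull this integral class back to $Y^\circ$ and to the complement of a finite set in $S'$. By (\ref{purity}) and its analogue for $S'$, we obtain classes $\tau\in H^2(Y,\Z)$ and $\tau'\in H^2(S',\Z)$ with the same pullback to $S'\times E$. With rational coefficients they are the pullbacks of $\cl v$. Therefore they are numerically trivial, and $\tau'^{\,2}=16\,\cl v^{\,2}=16v^2+36$.
\end{proof}

\begin{lemma}\label{degree16}
If $\Delta$ is a $\sigma$-invariant divisor on $Y$, then $\deg_E\Delta$ is divisible by $16$.
\end{lemma}

\begin{proof}
The morphism $\pi$ is \'etale above a dense open subset of $Z$. Above this open subset, $\Delta$ is the pullback of a divisor $M$ on $X$, and so $\deg_E\Delta=\deg_EM$. Since $H^1(S,\mc O_S)=0$, the pullback of $\mc O_X(M)$ to $S\times E$ is of the form $\mc M_1\boxtimes\mc M_2$. This line bundle is $\Gamma$-linearized. In particular the class of $\mc M_1$ is $\Gamma$-invariant, and so $\mc M_1$ admits a $\Gamma$-linearization by Lemma \ref{pic-invariant}. It follows that $\mc O_S\boxtimes\mc M_2$ and its pushforward $\mc M_2$ admit one as well. Thus $\mc M_2$ descends to $E/\Gamma$, and its degree is divisible by $16$.
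\end{proof}

\begin{thm}\label{threefold-thm}
Let $\beta\in\Br(X)[2]$ be as in Proposition \ref{b-prop}. For every extension $K'/K$ of odd degree, $(L\otimes_KK'/K',\beta_{K'})$ does not have Albert descent.
\end{thm}

\begin{proof}
Let $\tau$ be as in Proposition \ref{tau-prop}. By Proposition \ref{parity}, it suffices to show that $b^2\cdot\tau$ is odd, and that $b\cdot\Delta\cdot\tau$ is even for every $\sigma$-invariant divisor $\Delta$.

We compute on the cover $S'\times E\to Y$ of degree $16$. Since $H^1(S',\Z)=0$, we have $H^2(S'\times E,\Z)=H^2(S',\Z)\oplus H^2(E,\Z)$. In this decomposition, $\tau$ pulls back to $(\tau',0)$ and $b$ pulls back to $(b',4)$ for some $b'$. A divisor $D$ on $Y$ pulls back to $(D',\deg_ED)$, where $D'$ is a divisor class and hence $D'\cdot\tau'=0$. Therefore
\[b\cdot\tau^2=\frac{\tau'^{\,2}}{4},\qquad b^2\cdot\tau=\frac{b'\cdot\tau'}{2},\]
and
\begin{equation}\label{bdt}
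b\cdot D\cdot\tau=\frac{\deg_ED}{16}\,(b'\cdot\tau')=\frac{\deg_ED}{8}\,(b^2\cdot\tau).
\end{equation}
By (\ref{bdt}) and Lemma \ref{degree16}, the number $b\cdot\Delta\cdot\tau$ is even.

Since $b$ and $\tau$ are integral, the formulas of Cartan and Wu give
\[b^2\cdot\tau+b\cdot\tau^2\equiv\on{Sq}^2(b\cdot\tau)\equiv b\cdot K_Y\cdot\tau\pmod 2.\]
The canonical divisor satisfies $\deg_EK_Y=0$, so the right-hand side vanishes by (\ref{bdt}). Thus $b^2\cdot\tau$ has the same parity as $\tau'^{\,2}/4$, which is odd.
\end{proof}

\begin{rmk}
Theorem \ref{threefold-thm} implies that $\beta_K$ has no Albert form, so that it has exponent $2$ and index $8$. The existence of such classes on complex threefolds is Perry's theorem \cite{perry}. That theorem does not by itself give indecomposable algebras: by Theorem \ref{main-thm}(1), the division algebra of class $\beta_K$ is a product of three quaternion algebras. The choice of $L$ also matters, since Albert descent holds for any quadratic extension which splits one of the three factors.
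\end{rmk}

\section{Proof of Theorems \ref{main-thm} and \ref{universal-thm}}

\begin{proof}[Proof of Theorem \ref{universal-thm}]
The morphism $Y\to X$ is defined over $\cl{\Q}$. Extensions of algebraically closed ground fields change neither \'etale cohomology with coefficients in $\mu_2$ nor the index of a Brauer class of a function field. We may therefore find a number field $k_1\subset\C$, a model $X_1$ of $X$ over $k_1$ with function field $K_1$, an element $a\in K_1^\times$ and a class $\beta_1\in\Br(K_1)[2]$ such that:
\begin{itemize}
\item[--] $L=K(\sqrt a)$ and $(\beta_1)_K=\beta_K$, and
\item[--] the index of $\beta_1$ over $K_1(\sqrt a)$ divides $4$.
\end{itemize}
The class $\beta_1+(a,t)\in\Br(K_1(\!(t)\!))$ has exponent $2$, and its index divides $4$ after adjoining $\sqrt a$. Hence it is represented by a central simple algebra $\widehat A$ of degree $8$.

By the primitive element theorem, $K_1$ is the function field of an integral hypersurface $V\subset\A^4_{\Q}$. The completion of $\Q(z_1,\dots,z_4)$ along $V$ is isomorphic to $K_1(\!(t)\!)$. By Corollary \ref{approx}, the algebra $\widehat A$ comes from an algebra $A$ of degree $8$ and exponent $2$ over $\Q(z_1,\dots,z_4)$.

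Let $F/k(z_1,\dots,z_4)$ be as in the statement, and suppose that the class of $A_F$ is a sum of three quaternion classes. The extension and this equality are defined over a finitely generated subfield of $k$, so we may assume that $k\subset\C$. The tensor product of $F$ and $\C(z_1,\dots,z_4)$ over $k(z_1,\dots,z_4)$ has a factor of odd degree. Replacing $F$ by this factor, we may assume that $k=\C$.

The hypersurface $V_{\C}$ is reduced, and the inclusion $k_1\subset\C$ determines a component of it with function field $K$. Since $F$ has odd degree, the valuation of this component has an extension to $F$ with odd ramification index and odd residue degree. Let $K'/K$ be the extension of residue fields. The completion of $F$ contains $K_1(\!(t)\!)$. As we are in characteristic zero, it has a coefficient field containing $K_1$, and so we may identify it with $K'(\!(\varpi)\!)$ as a $K_1$-algebra. In this field $t$ has odd valuation, and the class of $A$ is $\beta_{K'}+(a,t)$. The element $a$ is not a square in $K'$, because $[K':K]$ is odd. By Lemma \ref{laurent}, the pair $(K'(\sqrt a)/K',\beta_{K'})$ has Albert descent. This contradicts Theorem \ref{threefold-thm}.

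It remains to prove the last assertion. By Albert's theorem, a class of exponent at most $2$ and index at most $4$ is a sum of two quaternion classes. Hence $A_F$ is a division algebra. A non-trivial decomposition of $A_F$ would have a quaternion factor and a factor of degree $4$. The latter would have exponent $2$, and so the class of $A_F$ would again be a sum of three quaternion classes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm}]
(1) Let $D$ be a central division $F$-algebra of exponent $2$. By Merkurjev's theorem, its class is $c(q)$ for some anisotropic form $q$ in $I^2F$. The field $F$ is $C_3$, and so $\dim q\leq8$. The Clifford invariant of a $2r$-dimensional form in $I^2F$ is a sum of $r-1$ quaternion classes. Thus $D$ is Brauer equivalent to a tensor product of three quaternion algebras. If $D$ has degree $8$, it is isomorphic to this product. Otherwise $D$ has degree $2$ or $4$, and we apply Albert's theorem.

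(2) We claim that $F$ has odd degree over a purely transcendental extension of $k$. Write $F$ as the function field of an integral hypersurface of degree $e$ in $\P^{d+1}_k$. If $e$ is odd, we project from a point outside the hypersurface. If $e$ is even, we project from a smooth point of the hypersurface, which gives a rational map of degree $e-1$. This proves the claim.

Thus $F$ is an extension of odd degree of $k'(z_1,\dots,z_4)$, where $k'=k(z_5,\dots,z_d)$. By Theorem \ref{universal-thm}, the algebra $A_F$ is an indecomposable division algebra of degree $8$ and exponent $2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{descent-cor}]
Let $L/K$ and $\beta$ be as in Theorem \ref{threefold-thm}, and let $B$ be the algebra of degree $4$ and class $\beta_L$. It is a biquaternion algebra by Albert's theorem, and its corestriction has class $2\beta_K=0$. Suppose that $B\cong B_0\otimes_KL$. Taking corestrictions, we see that the exponent of $B_0$ divides $2$. Hence $B_0$ is a biquaternion algebra, and any Albert form of $B_0$ shows that $(L/K,\beta_K)$ has Albert descent. This contradicts Theorem \ref{threefold-thm}.
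\end{proof}

\end{document}
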